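\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\BM}{\mathfrak B_M}
\newcommand{\CM}{\mathcal M}
\newcommand{\CG}{\mathcal G}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Motion of solitons for the stochastic Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Korteweg--de Vries equation on the line with a multiplicative noise of strength $\eps$, white in time and homogeneous in space. A soliton is known to persist while $\eps^2t$ is small. We determine the motion on the time scale $\eps^{-2}$, where the amplitude changes by order one and the radiation has an $L^2$-norm of order one. For every initial datum in $H^1$, the soliton parameters, defined through the eigenvalues of the Lax operator, converge to independent diffusions with explicit coefficients. For a single soliton we also prove stochastic stability: with probability tending to one, the solution is close to a soliton on a half-line containing its crest, uniformly on this time scale. The proof uses It\^o calculus along the manifold of solitons, together with a rigidity property of the deterministic flow.
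\end{abstract}

\maketitle
\noindent\textbf{Keywords:} {\small Stochastic KdV, soliton motion, multiplicative noise, invariant manifold, averaging, stochastic stability, It\^o calculus.}

\section{Introduction}

\subsection{The problem}
We study the initial value problem
\begin{equation}\label{eq}
du=-(u_{xxx}+6uu_x)\,dt+\eps^2\gamma u\,dt+\eps u\,dW,\qquad u(0)=u_0\in H^1(\R).
\end{equation}
Here $0<\eps\le1$ is small, $W$ is a spatially homogeneous Wiener process with covariance $q$, and the product is understood in the It\^o sense. The constant $\gamma\in\R$ is arbitrary. The value $\gamma=q(0)/2$ gives the Stratonovich equation, and other values describe weak damping or amplification.

For $\eps=0$ this is the KdV equation. Its solitons are asymptotically stable, by the work of Pego and Weinstein \cite{PW} and of Martel and Merle \cite{MM}. Their response to small perturbations was computed formally from the scattering transform in \cite{KM,KN}, and Wadati \cite{Wa} solved the case of a spatially constant additive noise. Garnier \cite{Ga} derived effective long-time equations for several random perturbations, starting from a perturbative approximation of the scattering data.

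The rigorous modulation theory is due to de Bouard and Debussche, for additive noise in \cite{BD1} and for \eqref{eq} in \cite{BD3}. They showed that the solution stays near a randomly modulated soliton in $H^1$ as long as $\eps^2t$ is small. Westdorp and Hupkes \cite{WH1} proposed approximations for the amplitude on longer times and tested them numerically. In \cite{WH2} they proved stability in an exponentially weighted norm, allowing a deterministic forcing to change the amplitude by order one. This result also needs $\eps^2t$ to be small. On the circle, where the spectrum is discrete and nothing escapes to infinity, an averaging theorem for the damped and driven KdV equation was proved by Kuksin and Piatnitski \cite{KP}.

To our knowledge it has remained open whether a soliton survives until the noise has changed its amplitude by order one, that is for $t\sim\eps^{-2}$, and which law the amplitude then follows. The obstacle is that the radiation is no longer small (see Remark \ref{rem:rad}). We answer both questions, and we obtain the law of the amplitudes for arbitrary data.

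Our starting point is the method used by Antonopoulou, Bates, Bl\"omker and Karali \cite{ABBK} for a droplet of the mass-conserving Allen--Cahn equation. They derive by It\^o calculus an exact equation for a coordinate along a manifold of profiles. They evaluate its coefficients on the manifold, and justify this on long times by exit time estimates based on high moments. Related reductions for dissipative fronts are given in \cite{Fu,EFHP}. In all these works the manifold attracts a neighborhood of itself. Equation \eqref{eq} is Hamiltonian for $\eps=0$, so a substitute for the attraction is needed.

\subsection{Assumptions on the noise}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\R)$. Let $(e_i)$ be an orthonormal basis and $(\beta_i)$ independent Brownian motions. As in \cite{BD3}, we assume
\[
W(t)=\sum_i\beta_i(t)h_i,\qquad h_i=\vartheta*e_i,\qquad 0\ne\vartheta\in H^1(\R)\cap L^1(\R).\leqno{\rm(N)}
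\]
The covariance is then bounded and integrable, and
\[
q(x-y)=\sum_ih_i(x)h_i(y)=\int\cos(k(x-y))\,\mu(dk),\qquad \mu(dk)=\tfrac1{2\pi}|\hat\vartheta(k)|^2dk .
\]
Let $E(u)=\int(u_x^2-2u^3)$. By a solution we mean an adapted process with paths in $C([0,\infty);H^1)$ that satisfies \eqref{eq} in $H^{-2}$ and obeys the It\^o formulas
\begin{equation}\label{massen}
\begin{split}
d\|u\|^2&=\eps^2(2\gamma+q(0))\|u\|^2dt+2\eps(u^2,dW),\\
dE(u)&=\eps^2\Big[(2\gamma+q(0))\|u_x\|^2+\|\vartheta'\|^2\|u\|^2-6(\gamma+q(0))\int u^3\Big]dt+d(\text{local martingale}).
\end{split}
\end{equation}
Such a solution exists for every $u_0\in H^1$ by \cite{BD2,BD3}. These papers take $\gamma=0$; the bounded linear term does not affect the construction, cf.\ \cite{WH2}. We shall not use uniqueness for \eqref{eq}.

\subsection{The soliton}
The solitons of KdV are $Q_\kappa(x-y-4\kappa^2t)$, where
\[
Q_\kappa(x)=2\kappa^2\sech^2(\kappa x),\qquad \|Q_\kappa\|^2=\tfrac{16}3\kappa^3 .
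\]
For $u\in L^2$, the Lax operator $H_u=-\partial_x^2-u$ has essential spectrum $[0,\infty)$ and simple negative eigenvalues $-\kappa_1^2<-\kappa_2^2<\dots$, with normalized eigenfunctions $\psi_j$. We set $\kappa_j=0$ if there are fewer than $j$ eigenvalues. The maps $u\mapsto\kappa_j^2$ are Lipschitz on bounded subsets of $L^2$, uniformly in $j$. Where $\kappa_j>0$, both $\kappa_j$ and $\psi_j^2\in H^2$ depend analytically on $u$. The soliton $Q_\kappa$ has the single eigenvalue $-\kappa^2$, with $\psi_1^2=Q_\kappa/(4\kappa)$.

We use two published results about the deterministic problem. The first consists of the inequalities
\begin{equation}\label{ZF}
\sum_j\kappa_j^3\le\tfrac3{16}\|u\|^2,\qquad 2\int u^3\le\|u_x\|^2+\tfrac{12}5\kappa_1^2\|u\|^2\qquad(u\in H^1).
\end{equation}
For Schwartz functions, the trace formulas of Zakharov and Faddeev \cite{ZF} give the first inequality and $-E(u)\le\frac{64}5\sum\kappa_j^5$, hence the second. Both extend to $H^1$ by density.

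The second result is global well-posedness of KdV in $H^1$ \cite{KPV}, together with uniqueness of distributional solutions in $L^\infty_tL^2_x$ \cite{Zh}. Call a distributional solution $v\in L^\infty(\R;H^1)$ of KdV an \emph{entire solution}. Then every entire solution lies in $C(\R;H^1)$ and is the limit in $H^1$, locally uniformly in time, of solutions in $C^\infty(\R;H^\infty)$. In particular it conserves $\|v\|$ and every $\kappa_j$.

\subsection{The manifold}
Let
\[
\CM:=\{Q_\kappa(\cdot-y):\ \kappa>0,\ y\in\R\}.
\]
If $\kappa_1(u)>0$, we write $\psi=\psi_1>0$ and let $\xi(u)$ be the median of the probability density $\psi^2$. The pair $(\kappa_1,\xi)$ extends the coordinates $(\kappa,y)$ of $\CM$. At $Q_\kappa$ the derivative of $\kappa_1$ is $h\mapsto(Q_\kappa,h)/(8\kappa^2)$. Thus, to first order, $\kappa_1$ is the coordinate defined by an orthogonality condition, as in \cite{ABBK,BD3}. Its advantage is that it is exactly conserved for $\eps=0$.

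Let $\BM=\{u:\|u\|_{H^1}\le M\}$, with the topology of locally uniform convergence. This is a compact metrizable space. We write $S_xu=u(\cdot+x)$.

\begin{definition}
A path $v\in C(I;H^1)$ with values in $\BM$ is an \emph{$\eta$-solution} on the interval $I$ if
\[
\Big\|v(t)-v(s)+\int_s^t(v_{xxx}+6vv_x)\,dt'\Big\|\le\eta\qquad\text{for all }s,t\in I,\ |t-s|\le1 .
\]
\end{definition}

Interpolation between $H^{-2}$ and $H^1$ shows that an $\eta$-solution satisfies
\begin{equation}\label{equi}
\|v(t)-v(s)\|_\infty\le C_M(|t-s|+\eta)^{1/6}\qquad(|t-s|\le1).
\end{equation}
A locally uniform limit of $\eta_n$-solutions with $\eta_n\to0$ solves KdV in the sense of distributions.

\subsection{Main results}
Define
\begin{equation}\label{AB}
A(p)=\Big(\frac{\pi p(p^2+4)}{12\sinh(\pi p/2)}\Big)^2,\qquad
B(p)=\frac\pi{36}\int_\R\frac{(p+2k)^2(1+(k-p)^2)^2}{(1+k^2)^2\cosh^2(\pi(k-p)/2)}\,dk,
\end{equation}
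and
\begin{equation}\label{bs}
\sigma(\kappa)^2=\kappa^2\int A(k/\kappa)\,\mu(dk),\qquad
b(\kappa)=\frac{2\gamma}3\kappa+\frac\kappa2\int(B-A)(k/\kappa)\,\mu(dk).
\end{equation}

In Section 2 we derive an exact equation for the eigenvalues and then average it. Theorem \ref{main1} states that, for every $u_0\in H^1$, the numbers $\kappa_j(u(t/\eps^2))$ converge in law to independent solutions of
\begin{equation}\label{sde}
dY=b(Y)\,dt+\sigma(Y)\,d\beta .
\end{equation}
The datum may be large and may contain infinitely many solitons. The theorem includes the statement that the radiation produces no new soliton of macroscopic size. By Corollary \ref{cor:prof}, at most times the solution has the shape of the corresponding soliton where an eigenfunction is concentrated.

In Section 3 we take $u_0\in\CM$. Theorem \ref{main2} shows that $u(t,\xi(t)+\cdot)-Q_{\kappa_1(t)}$ tends to zero in $L^2(-R,\infty)$ for every $R$, uniformly for $t\le T\eps^{-2}$. It also shows that the rescaled position converges to $4\int_0^tY^2$. Here $T$ is arbitrary.

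Section 4 is deterministic and independent of the other two. It shows that the solitons are the only solutions with a bound state that are statistically stationary up to translations. This takes the place of the spectral gap of \cite{ABBK}. Several ideas in it are borrowed. One-sided monotonicity of the mass and its use in Liouville theorems are due to Martel and Merle \cite{MM}. The Miura map \cite{Mi} was used for soliton stability in \cite{MV,BK}. Identifying time averages through stationary limits is the strategy of \cite{GPV}, and our treatment of translations is in the spirit of \cite{MuV}. The new point is to combine these tools for radiation of arbitrary size.

\section{Stochastic dynamics}

\subsection{The exact stochastic equation for the eigenvalues}
We begin with the exit time $\tau_M=\inf\{t:\|u(t)\|_{H^1}\ge M\}$, for $M>\|u_0\|_{H^1}$.

\begin{lemma}\label{exit}
For every $T>0$ we have $\PP(\tau_M\le T\eps^{-2})\le C(T,u_0)M^{-2}$, uniformly in $\eps$. For fixed $M$, the probability that $u$ is not an $\eps^{1/2}$-solution on $[0,\tau_M\wedge T\eps^{-2}]$ is $\mathcal O(\eps^N)$ for every $N$.
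\end{lemma}

\begin{proof}
By the Gagliardo--Nirenberg inequality, $\int|u|^3\le\frac14\|u_x\|^2+C\|u\|^{10/3}$. So for large $C_0$, the functional $V=E(u)+C_0(1+\|u\|^2)^2$ is comparable to $\|u_x\|^2+(1+\|u\|^2)^2$. By \eqref{massen} its drift is at most $C\eps^2V$. Hence $e^{-C\eps^2t}V$ is a nonnegative supermartingale, and the maximal inequality gives the first claim.

Before $\tau_M$ we have $\sum_i\|uh_i\|^2\le q(0)M^2$. By the Burkholder--Davis--Gundy inequality, the oscillation in $L^2$ of $\eps\int_0^{t\wedge\tau_M}u\,dW$ over a unit interval has $p$-th moment at most $C_p\eps^p$. There are at most $1+T\eps^{-2}$ such intervals to consider, and the term $\eps^2\gamma u$ contributes $\mathcal O(\eps^2)$ on each. Chebyshev's inequality bounds the probability in question by $C_p\eps^{p/2-2}$, for every $p\ge2$.
\end{proof}

Two eigenvalues can come very close to each other, so we work with symmetric functions. For $f\in C_c^\infty(0,\infty)$ define $F\in C_c^\infty(-\infty,0)$ by $F(-\kappa^2)=f(\kappa)$, and put
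\[
\Phi_f(u)=\sum_jf(\kappa_j(u))=\int F(H_u)(x,x)\,dx .
\]
By \eqref{ZF} the number of nonzero terms is bounded on bounded sets. Therefore $\Phi_f$ is smooth on $L^2$, and
\[
D\Phi_f(u)[h]=(\rho,h),\qquad \rho(x)=-F'(H_u)(x,x)=\sum_j\frac{f'(\kappa_j)}{2\kappa_j}\psi_j(x)^2 .
\]

Let $G_z(x,y)$ be the kernel of $(H_u-z)^{-1}$. For $u$ bounded in $L^2$ and $z$ bounded, this operator maps $H^{-1}$ to $H^1$ with norm at most $C/|\mathrm{Im}\,z|$. Thus
\begin{equation}\label{green}
|G_z(x,y)|+\|G_z(x,\cdot)\|\le C/|\mathrm{Im}\,z| .
\end{equation}
The Helffer--Sj\"ostrand formula \cite{Da} reads $F(H_u)=\frac1\pi\int\bar\partial\widetilde F(z)(H_u-z)^{-1}d^2z$. Here $\widetilde F$ is a compactly supported extension of $F$ with $\bar\partial\widetilde F=\mathcal O(|\mathrm{Im}\,z|^N)$, and $N$ is as large as we wish. We apply it to $F'$ and differentiate with the resolvent identity. This gives
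\[
D^2\Phi_f(u)[h,h]=\iint K(x,y)h(x)h(y),\qquad K(x,y)=-\frac1\pi\int\bar\partial\widetilde{F'}(z)\,G_z(x,y)^2\,d^2z .
\]
By \eqref{green}, $|K(x,y)|$ and $\int|K(x,y)|dy$ are bounded, and $D^2\Phi_f$ is Lipschitz, on bounded subsets of $L^2$.

\begin{lemma}\label{ito}
We have $d\Phi_f(u)=\eps^2\mathfrak b_f(u)\,dt+\eps(u\rho,dW)$, and the martingale part has quadratic variation $\eps^2\mathfrak a_f(u)\,dt$, where
\begin{align*}
\mathfrak b_f(u)&=\gamma(u,\rho)+\frac12\iint q(x-y)K(x,y)u(x)u(y),\\
\mathfrak a_f(u)&=\iint q(x-y)(u\rho)(x)(u\rho)(y).
\end{align*}
\end{lemma}

\begin{proof}
Mollify \eqref{eq} in space and apply It\^o's formula in $L^2$. The map $u\mapsto\rho$ is continuous from $H^1$ to $H^2$ and bounded on bounded sets. So before $\tau_M$ we can remove the mollification by dominated convergence. It remains to check that $(\rho,u_{xxx}+6uu_x)=0$. The function $p=\psi_j^2$ satisfies $p'''=4(\kappa_j^2-u)p'-2u_xp$. Hence
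\[
(p,u_{xxx}+6uu_x)=-\int up'''-3\int u^2p'=-4\kappa_j^2\int up' .
\]
The last integral equals $2\int(\kappa_j^2\psi_j-\psi_j'')\psi_j'=0$.
\end{proof}

Next we evaluate the coefficients on the manifold. Let $\CG=b\,\partial_\kappa+\frac12\sigma^2\partial_\kappa^2$ be the generator of \eqref{sde}.

\begin{lemma}\label{onM}
If $u\in\CM$ or $\kappa_1(u)=0$, then $\mathfrak b_f(u)=\Phi_{\CG f}(u)$ and $\mathfrak a_f(u)=\Phi_{(\sigma f')^2}(u)$.
\end{lemma}

\begin{proof}
If $\kappa_1(u)=0$, then $\Phi_f$ vanishes near $u$ and all terms are zero. Near $Q_\kappa$ we have $\Phi_f=f(\kappa_1)$. Perturbation theory for a simple eigenvalue gives
\[
D\kappa_1[h]=\frac{(\psi^2,h)}{2\kappa},\qquad D^2\kappa_1[h,h]=\frac{(h\psi,\mathcal Rh\psi)-(D\kappa_1[h])^2}\kappa ,
\]
where $\mathcal R$ is the inverse of $H_{Q_\kappa}+\kappa^2$ on $\psi^\perp$, extended by zero. By the spectral representation of $q$, we must sum over $h=Q_\kappa\cos kx$ and $h=Q_\kappa\sin kx$, and integrate against $\mu(dk)$. Scaling reduces this to $\kappa=1$ and frequency $p=k/\kappa$, with $\psi=2^{-1/2}\sech x$.

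First, $D\kappa_1[Q_1e^{ipx}]=\frac12\int e^{ipx}\sech^4x\,dx=\sqrt{A(p)}$, which equals $2/3$ at $p=0$. Second, with $\mathcal D=\partial_x+\tanh x$ we have $H_{Q_1}+1=\mathcal D^*\mathcal D$ and $\mathcal D\mathcal D^*=1-\partial_x^2$. So $\mathcal R=\mathcal D^*(1-\partial_x^2)^{-2}\mathcal D$. The Fourier transform of $\mathcal D(e^{ipx}Q_1\psi)$ at $k$ is
\[
\sqrt2\,i\,\frac{p+2k}3\cdot\frac\pi2\,\frac{1+(k-p)^2}{\cosh(\pi(k-p)/2)} .
\]
Plancherel's theorem now gives $\|(1-\partial_x^2)^{-1}\mathcal D(e^{ipx}Q_1\psi)\|^2=B(p)$. The chain rule for $f(\kappa_1)$ yields the claim with the coefficients \eqref{bs}.
\end{proof}

\subsection{The limiting stochastic o.d.e.}
The solution is not close to $\CM$ in any global norm. We use instead that the coefficients are integrals of local quantities.

\begin{definition}\label{adm}
A continuous function $g:\BM\to\R$ is an \emph{admissible density} if
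\[
|g(u)|\le e(u)\,\varpi(u),\qquad \varpi(u)=u(0)^2+\int w(y)u(y)^2dy,
\]
for some $0\le w\in L^1$ and some bounded function $e$ with $e(u)\to0$ as $u\to0$ in $\BM$. We write $\bar g(u)=\int g(S_xu)\,dx$. This function is bounded on $\BM$.
\end{definition}

\begin{lemma}\label{dens}
The function $F(H_u)(0,0)$ is an admissible density. Each of $\Phi_f$, $\mathfrak a_f$ and $\mathfrak b_f$ is of the form $\bar g$ with $g$ admissible.
\end{lemma}

\begin{proof}
If $u_n\to u$ in $\BM$, then $(u_n-u)G_z(\cdot,y)\to0$ in $L^2$, where $G_z$ belongs to $u$. By the resolvent identity and \eqref{green}, the Green functions converge pointwise. Hence $F(H_u)(x,y)$, $\rho(x)$ and $K(x,y)$ are continuous on $\BM$. They are uniformly bounded, and they vanish at $u=0$.

Let $\operatorname{supp}f\subset[\delta,\infty)$ and $w=|q|+e^{-\delta|\cdot|}$. Since $\psi_j=(\kappa_j^2-\partial_x^2)^{-1}(u\psi_j)$, for $\kappa_j\ge\delta$ we have
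\[
\psi_j(0)^2\le C\varpi(u)\int e^{-\delta|y|}\psi_j(y)^2dy .
\]
Take a nonnegative $f_1\in C_c^\infty(0,\infty)$ equal to one on $\operatorname{supp}f$. Then
\[
|F(H_u)(0,0)|\le C\varpi(u)\int e^{-\delta|y|}F_1(H_u)(y,y)\,dy ,
\]
and the integral tends to zero as $u\to0$. This proves the first claim, and it also covers the density $u(0)\rho(0)$.

The two remaining densities have the form $u(0)\int q(y)k(y)u(y)dy$, with $k(y)=K(0,y)$ or $k(y)=\rho(0)\rho(y)$. They are continuous and bounded in modulus by $\varpi(u)(\int|q|k^2)^{1/2}$.
\end{proof}

The following deterministic statement is proved in Section \ref{sec:av}.

\begin{theorem}\label{aver}
Let $g$ be admissible. Assume that $\bar g(u)=0$ for all $u\in\BM$ such that $u\in\CM$ or $\kappa_1(u)=0$. If $v_n$ is an $\eta_n$-solution on $[0,T_n]$, with $\eta_n\to0$ and $T_n\to\infty$, then
\[
\frac1{T_n}\int_0^{T_n}\bar g(v_n(t))\,dt\longrightarrow0 .
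\]
\end{theorem}

Suppose that $g$ satisfies these assumptions for every $M$. Then Lemma \ref{exit} and the boundedness of $\bar g$ on $\BM$ give
\begin{equation}\label{repl}
\sup_{t\le T}\Big|\eps^2\int_0^{t/\eps^2}\bar g(u(s))\,ds\Big|\longrightarrow0\quad\text{in probability.}
\end{equation}

We also need some properties of \eqref{sde}. The function $\sqrt A$ belongs to the Schwartz class. Substituting $m=k-p$ in \eqref{AB} shows that all $(p\partial_p)^nB$ are bounded. In the variable $y=\log\kappa$, the diffusion \eqref{sde} can therefore be realized with a drift and an $L^2(\mu)$-valued noise coefficient $\sqrt{A(e^{-y}\,\cdot)}$ that are bounded together with all their derivatives. So it is well posed, it stays in $(0,\infty)$, and $\EE\sup_{t\le T}Y(t)^3\le CY(0)^3$. Let $P_t$ be its semigroup. Differentiability of the flow and the Gaussian tails of $\log(Y(t)/Y(0))$ give, for $\varphi\in C_c^\infty(0,\infty)$,
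\begin{equation}\label{semi}
|\partial_y^nP_t\varphi|\le Ce^{-5|y|}\qquad(n\le2,\ t\le T).
\end{equation}

\begin{theorem}\label{main1}
Assume {\rm(N)}, and let $u_0\in H^1(\R)$ and $T>0$. Let $Y_j$ be independent solutions of \eqref{sde} with $Y_j(0)=\kappa_j(u_0)$, where $Y_j\equiv0$ if $\kappa_j(u_0)=0$. As $\eps\to0$, the process
\[
X^\eps(t)=\big(\kappa_j(u(t/\eps^2))\big)_{j\ge1}
\]
converges in law in $C([0,T];\ell^\infty)$ to the decreasing rearrangement of $(Y_j(t))_{j\ge1}$.
\end{theorem}

\begin{proof}
For a sequence $X$ write $\langle X,f\rangle=\sum_jf(X_j)$.

\emph{Step 1: tightness.} The set of decreasing nonnegative sequences with $\sum X_j^3\le R$ is compact in $\ell^\infty$. By \eqref{ZF} and Lemma \ref{exit}, $X^\eps$ stays in this set with probability close to one if $R$ is large. On it, the functions $\langle\cdot,f\rangle$ are continuous and separate points. So finitely many of them control the $\ell^\infty$-distance to any given accuracy. Each $\langle X^\eps,f\rangle$ is tight in $C([0,T])$ by Lemma \ref{ito}, because $\mathfrak a_f$ and $\mathfrak b_f$ are bounded on $\BM$. Hence $X^\eps$ is tight. Every limit point $X$ satisfies $\sup_t\sum_jX_j(t)^3<\infty$ almost surely, so $\sum_jX_j(t)^4$ is continuous in $t$.

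\emph{Step 2: the martingale problem.} By Lemmas \ref{onM} and \ref{dens}, \eqref{repl} applies to $\mathfrak b_f-\Phi_{\CG f}$ and to $\mathfrak a_f-\Phi_{(\sigma f')^2}$. Weak limits of continuous local martingales are local martingales \cite[Ch.~IX, \S1]{JS}. We apply this to the martingale in Lemma \ref{ito} and to its compensated square. It follows that
\[
\langle X(t),f\rangle-\int_0^t\langle X(s),\CG f\rangle\,ds
\]
is a continuous local martingale in the filtration of $X$, with quadratic variation $\int_0^t\langle X(s),(\sigma f')^2\rangle ds$. By approximation with finite sums of products, the same holds for smooth time-dependent $f$ with fixed compact support, with $\partial_t+\CG$ in place of $\CG$.

\emph{Step 3: identification.} Fix $t_1\le T$ and $\varphi\in C_c^\infty(0,\infty)$ with $0\le\varphi\le\frac12$. Put $f_t=-\log(1-P_{t_1-t}\varphi)$. Then
\[
\mathcal Nf:=\partial_tf+\CG f-\tfrac12(\sigma f')^2=0 .
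\]
Let $f^n=\chi(y/n)f$, where $0\le\chi\le1$ is a smooth cutoff equal to one on $[-1,1]$. By \eqref{semi}, $|\mathcal Nf^n|+|f-f^n|\le Ce^{-n}\kappa^4$. By Step 2 and It\^o's formula,
\[
e^{-\langle X(t),f^n_t\rangle}+\int_0^te^{-\langle X(s),f^n_s\rangle}\langle X(s),\mathcal Nf^n_s\rangle\,ds
\]
is a local martingale. Stop it when $\sum X_j^4$ reaches a large level, and let $n\to\infty$. We find that $e^{-\langle X(t),f_t\rangle}$ is a bounded local martingale, hence a martingale. Thus, for $t\le t_1$,
\[
\EE\Big[\prod_j\big(1-\varphi(X_j(t_1))\big)\,\Big|\,X(s),\,s\le t\Big]=\prod_j\big(1-P_{t_1-t}\varphi(X_j(t))\big).
\]
The right side is the Laplace functional of independent particles moving by \eqref{sde}. This determines the finite-dimensional distributions of $X$.
\end{proof}

The eigenvalues describe actual solitons in the following sense.

\begin{corollary}\label{cor:prof}
For all $\delta,R,T>0$, as $\eps\to0$,
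\[
\eps^2\int_0^{T/\eps^2}\sum_{j:\,\kappa_j(t)\ge\delta}\int\psi_j(t,x)^2\inf_{y}\|u(t)-Q_{\kappa_j(t)}(\cdot-y)\|_{L^\infty(x-R,x+R)}\,dx\,dt\longrightarrow0
\]
in probability.
\end{corollary}

\begin{proof}
Let $f\ge0$ be supported in a compact interval $I\subset(0,\infty)$. The density
\[
g(u)=F(H_u)(0,0)\inf_{\kappa\in I,\,y\in\R}\|u-Q_\kappa(\cdot-y)\|_{L^\infty(-R,R)}
\]
is admissible and nonnegative. It vanishes on $\CM$ and whenever $\kappa_1(u)=0$, so \eqref{repl} applies. On $\BM$ the number of $\kappa_j\ge\delta$ is bounded, and $\kappa_j\le\sqrt M$. Use a partition of unity on $[\delta,\sqrt M]$ with short supports, and the continuity of $\kappa\mapsto Q_\kappa\in L^\infty$.
\end{proof}

\subsection{Interpretation of the result}

\begin{remark}[The radiation is of order one]\label{rem:rad}
Let $u_0\in\CM$. The first inequality in \eqref{ZF} is an equality at $Q_1$. Its second variation in the directions $Q_1\cos px$ and $Q_1\sin px$ gives $\frac32(A+B)\le1$. The function $A+B$ is real analytic and vanishes at infinity, so the inequality is strict almost everywhere. Therefore
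\[
\CG\kappa^3=\kappa^3\Big(2\gamma+\frac32\int(A+B)(k/\kappa)\,\mu(dk)\Big)<(2\gamma+q(0))\kappa^3 .
\]
By \eqref{massen}, $\EE\|u(t/\eps^2)\|^2=e^{(2\gamma+q(0))t}\|u_0\|^2$, and $\EE\|u(t/\eps^2)\|^4$ is bounded uniformly in $\eps$. Theorem \ref{main1} now shows that $\EE[\|u\|^2-\frac{16}3\kappa_1^3]$, at time $t/\eps^2$, has a positive limit for every $t>0$. Hence the $L^2$-distance from $u(t/\eps^2)$ to $\CM$ does not tend to zero. Stability on this time scale can only hold in a localized norm.
\end{remark}

\begin{remark}[Independence]
All solitons are driven by the same noise. They decouple because, at most times, any two of them are far apart, and $q$ decays. This remains true although their speeds may cross. No separation of the eigenvalues is assumed in Theorem \ref{aver}.
\end{remark}

\begin{remark}[Scope]
The proof uses compactness and gives no rate of convergence. It also uses the Lax operator, so it does not cover non-integrable generalized KdV equations.
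\end{remark}

\section{Stochastic stability}

In this section $u_0=Q_{\kappa_0}$, and we set $u(t)=Q_{\kappa_0}(\cdot-4\kappa_0^2t)$ for $t<0$. We write $\kappa_j(t)$ and $\xi(t)$ for $\kappa_j(u(t))$ and $\xi(u(t))$, with $\xi=0$ if $\kappa_1=0$.

Fix $T>0$ and $\alpha>0$. The limit in Theorem \ref{main1} is now $(Y,0,0,\dots)$ with $Y>0$. Together with Lemma \ref{exit}, this gives constants $M,\delta>0$ and numbers $\eta_\eps\to0$ such that the event
\[
\mathcal E_\eps=\big\{\text{on }(-\infty,(T+1)\eps^{-2}]:\ u\text{ is an $\eta_\eps$-solution in }\BM,\ \kappa_1\ge\delta,\ \kappa_2\le\eta_\eps\big\}
\]
has probability at least $1-\alpha$ for small $\eps$. Constants below may depend on $T$ and $\alpha$, but not on $\eps$.

\subsection{Bounds on the position}

\begin{lemma}\label{limits}
Let $\eps_n\to0$, let $u^n$ be a path in $\mathcal E_{\eps_n}$, and let $t_n\le T\eps_n^{-2}$. Along a subsequence,
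\[
v_n(t,x)=u^n\big(t_n+t,\ \xi(u^n(t_n))+x\big)
\]
converges locally uniformly to an entire solution $v$ in $\BM$ with $\kappa_1(v)\ge\delta$ and $\kappa_2(v)=0$. Moreover, $\kappa_1(v_n(t))\to\kappa_1(v)$ and $\xi(v_n(t))\to\xi(v(t))$, locally uniformly in $t$.
\end{lemma}

\begin{proof}
Convergence to an entire solution follows from \eqref{equi} and the Arzel\`a--Ascoli theorem. Since $\xi(v_n(0))=0$, Lemma \ref{cont} gives $\kappa_1(v(0))\ge\delta$ and $\kappa_2(v(0))=0$. These values are conserved by $v$. If $s_n\to s$, then $v_n(s_n)\to v(s)$ in $\BM$, and the second alternative of Lemma \ref{cont} applies.
\end{proof}

\begin{lemma}\label{pos}
For every $\zeta>0$ there is an $L$ such that, for small $\eps$, on $\mathcal E_\eps$,
\[
\Big|\xi(t)-\xi(s)-4\int_s^t\kappa_1^2\Big|\le\zeta(t-s+L)\qquad\text{for all }s\le t\le T\eps^{-2}.
\]
\end{lemma}

\begin{proof}
Let $C$ be the constant of Lemma \ref{speed}, and choose $L$ with $C(1+L)^{1/2}\le\zeta L/2$. For small $\eps$, the left side is at most $\zeta L$ whenever $t-s\le L$. Otherwise Lemma \ref{limits} would produce an entire solution that violates Lemma \ref{speed}. Now sum over consecutive intervals of length $L$.
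\end{proof}

\subsection{Weighted $L^2$-bounds}
Let $\phi$ be bounded with three bounded derivatives. It\^o's formula gives
\begin{equation}\label{kato}
d\int u^2\phi=\int\big[(4u^3-3u_x^2)\phi'+u^2\phi'''\big]dx\,dt+\eps^2(2\gamma+q(0))\int u^2\phi\,dx\,dt+2\eps(u^2\phi,dW).
\end{equation}
To justify it, mollify the equation in space. The dispersive term can then be integrated by parts, and all terms converge in the limit because $u\in H^1$. The same argument gives \eqref{kato} with $\eps=0$ for entire solutions.

\begin{lemma}\label{ahead}
There are $a>0$ and $K_0<\infty$ such that, for small $\eps$, with probability at least $1-2\alpha$ the event $\mathcal E_\eps$ occurs and
\begin{equation}\label{aheadb}
\sup_{t\le T\eps^{-2}}\int u(t,x)^2e^{a(x-\xi(t))}dx\le K_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $C_*$ be the constant of Lemma \ref{flux}. Choose $0<a<\delta$ with $C_*a^2\le\delta^2/2$, and so small that $\int\psi^2e^{a(x-\xi)}\le C$ on $\mathcal E_\eps$. This is possible by Lemma \ref{ground}. For $t\le0$ the bound \eqref{aheadb} is clear.

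Let $\Omega_n$ be the weight of Lemma \ref{flux} built from $\omega_n=\exp(a\min(x,2n-x))$, and let $\phi_n(x)=\int_{-\infty}^x\Omega_n$. The functions $\phi_n$ are bounded and increase with $n$ to a multiple of $e^{ax}$. Since $\Omega_n'\le a\Omega_n$, we have $\Omega_n\le a\phi_n$.

Put $J_n=\int u^2\phi_n$. On $\mathcal E_\eps$, for small $\eps$, \eqref{flux2} bounds the first integral on the right of \eqref{kato} by $a\delta^2J_n+Ce^{a\xi}$. The last term of \eqref{kato} equals $J_n\,dN_n$, where $N_n$ is a martingale with $d\langle N_n\rangle\le4\eps^2q(0)dt$. Variation of constants with the exponential martingale of $N_n$ gives, on $\mathcal E_\eps$ and for $0\le t\le T\eps^{-2}$,
\[
J_n(t)\le\Gamma_n\Big(e^{a\delta^2t}J_n(0)+C\int_0^te^{a\delta^2(t-s)}e^{a\xi(s)}ds\Big),
\]
where
\[
\Gamma_n=\exp\Big((2|\gamma|+q(0))T+2\sup_{t\le T\eps^{-2}}|N_n(t)|\Big).
\]
Lemma \ref{pos} with $\zeta=\delta^2$ gives $\xi(s)\le\xi(t)-3\delta^2(t-s)+C$. Also $\xi(0)=0$ and $J_n(0)\le C$. Hence $J_n(t)\le C\Gamma_ne^{a\xi(t)}$.

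By Doob's inequality the variables $\Gamma_n$ are tight, uniformly in $n$ and $\eps$. So for large $K_1$, the event $\mathcal E_\eps\cap\{\sup_tJ_ne^{-a\xi}>K_1\}$ has probability at most $\alpha$ for every $n$. These events increase with $n$, and monotone convergence completes the proof.
\end{proof}

\subsection{Long-time stability}

\begin{theorem}\label{main2}
Assume {\rm(N)} and let $u_0=Q_{\kappa_0}$. For all $T,R>0$, as $\eps\to0$,
\[
\sup_{0\le t\le T\eps^{-2}}\big\|u(t,\xi(t)+\cdot)-Q_{\kappa_1(t)}\big\|_{L^2(-R,\infty)}\longrightarrow0\quad\text{in probability.}
\]
Moreover, if $Y$ solves \eqref{sde} with $Y(0)=\kappa_0$, then
\[
\big(\kappa_1(t/\eps^2),\ \eps^2\xi(t/\eps^2)\big)\longrightarrow\Big(Y(t),\ 4\int_0^tY(s)^2ds\Big)
\]
in law, uniformly on $[0,T]$.
\end{theorem}

\begin{proof}
The second claim follows from Theorem \ref{main1} and Lemma \ref{pos}, since $\zeta$ and $\alpha$ are arbitrary.

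For the first claim it suffices to show that the supremum tends to zero uniformly over the paths in $\mathcal E_\eps$ that satisfy \eqref{aheadb}. Take any such paths $u^n$, with $\eps_n\to0$, and any times $t_n\le T\eps_n^{-2}$. Let $v$ be a limit as in Lemma \ref{limits}. By Fatou's lemma, $\int v(t)^2e^{a(x-\xi(v(t)))}\le K_0$ for all $t\le0$. Lemma \ref{rigid}(b) shows that $v(0)\in\CM$.

Since $\xi(v(0))=0$, we have $v(0)=Q_\kappa$ with $\kappa=\lim\kappa_1(v_n(0))$. Thus $v_n(0)-Q_{\kappa_1(v_n(0))}\to0$ locally uniformly. By \eqref{aheadb}, the tails at $+\infty$ are uniformly small in $L^2$. So the convergence holds in $L^2(-R,\infty)$.
\end{proof}

Interpolation with the $H^1$-bound gives the same result in $L^\infty(-R,\infty)$.

\section{Estimates}

This section contains the deterministic results used above.

\subsection{The ground state}
For $u\in H^1$ with $\kappa=\kappa_1>0$, put
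\[
r=\psi_x/\psi,\qquad\text{so that}\qquad u=\kappa^2-r^2-r_x,\qquad\text{and let}\qquad\tilde u=\kappa^2-r^2+r_x .
\]
The function $\tilde u$ is the Darboux transform of $u$. The spectral theorem gives
\begin{equation}\label{form}
\int u\varphi^2\le\|\varphi_x\|^2+\kappa_2^2\|\varphi\|^2+\kappa_1^2(\varphi,\psi)^2\qquad(\varphi\in H^1).
\end{equation}

\begin{lemma}\label{ground}
Let $u\in\BM$ and $\kappa_1^2-\kappa_2^2\ge\Delta>0$. With constants depending only on $M$ and $\Delta$,
\[
\psi(x)\le Ce^{-c|x-\xi|},\qquad\|r\|_\infty+\|r+\kappa\sgn(\cdot-\xi)\|+\|\tilde u\|_{H^1}\le C .
\]
Furthermore $\kappa_j(\tilde u)=\kappa_{j+1}(u)$, and $\tilde u=0$ if and only if $u\in\CM$.
\end{lemma}

\begin{proof}
The Riccati equation $r_x=\kappa^2-u-r^2$ has no global solution that somewhere satisfies $r^2>\kappa^2+\|u\|_\infty$. So $|r|\le C$, and the values of $\psi$ on any unit interval are comparable.

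For bounded Lipschitz $f$ we have
\[
\int f_x^2\psi^2=(f\psi,(H_u+\kappa^2)f\psi)\ge\Delta\operatorname{Var}_{\psi^2}(f).
\]
Let $I(x)=\int_x^\infty\psi^2$ and $x\ge\xi$. Take $f$ rising linearly from $0$ at $x$ to $1$ at $x+1$. Its variance is at least $I(x+1)/2$, because $\xi$ is the median. It follows that
\[
I(x)\le C\int_x^{x+1}\psi^2\le C\psi(x)^2=-CI'(x).
\]
Hence $I$ decays exponentially on $[\xi,\infty)$. Also $\psi(y)^2\le CI(y)\le CI(x)\le C\psi(x)^2$ for $y\ge x\ge\xi$. In particular $\psi$ decays exponentially.

Integrating the eigenvalue equation gives
\[
r(x)+\kappa=\int_x^\infty e^{-\kappa(y-x)}u(y)\frac{\psi(y)}{\psi(x)}\,dy .
\]
By Young's inequality, $\|r+\kappa\|_{L^2(\xi,\infty)}\le C$. The left half-line is treated in the same way. The Riccati equation then bounds $r_x$ in $H^1$, and hence also $\tilde u=u+2r_x$.

With $\mathcal D=\partial_x-r$ we have $H_u+\kappa^2=\mathcal D^*\mathcal D$ and $H_{\tilde u}+\kappa^2=\mathcal D\mathcal D^*$. These operators have the same nonzero spectrum \cite{De}, and $\mathcal D^*$ is injective because $1/\psi\notin L^2$. This gives the eigenvalues of $H_{\tilde u}$. Finally, $\tilde u=0$ means $r_x=r^2-\kappa^2$ with $r(\pm\infty)=\mp\kappa$. This is equivalent to $r=-\kappa\tanh(\kappa(x-\xi))$, that is, to $u=Q_\kappa(\cdot-\xi)$.
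\end{proof}

\begin{lemma}\label{cont}
Let $u_n\to u$ in $\BM$, with $\kappa_1(u_n)\ge\delta$ and $\kappa_2(u_n)\le\delta/2$. Then $\kappa_2(u)\le\liminf\kappa_2(u_n)$. If $\xi(u_n)$ is bounded, or if $\kappa_1(u)>\delta/2$, then $\kappa_1(u_n)\to\kappa_1(u)$ and $\xi(u_n)\to\xi(u)$.
\end{lemma}

\begin{proof}
The first claim follows from the min-max principle, since $\int u_n\varphi^2\to\int u\varphi^2$ for each $\varphi\in H^1$.

Suppose $\kappa_1(u)>\delta/2$. Apply \eqref{form} for $u_n$ with $\varphi=\psi(u)$. This gives $\liminf(\psi(u),\psi(u_n))>0$, so $\xi(u_n)$ is bounded by Lemma \ref{ground}.

If $\xi(u_n)$ is bounded, then $\psi(u_n)$ is bounded in $H^2$ and uniformly localized, hence precompact in $L^2$. Every limit point is a normalized nonnegative eigenfunction of $H_u$, so it is the ground state. The eigenvalues and the medians therefore converge.
\end{proof}

\begin{lemma}\label{speed}
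Let $v$ be an entire solution in $\BM$ with $\kappa_1^2-\kappa_2^2\ge\Delta>0$. Then $\tilde v$ is an entire solution, and
\[
|\xi(v(t))-\xi(v(0))-4\kappa_1^2t|\le C(M,\Delta)(1+|t|)^{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose first that $v$ is smooth, and put $Z=r_t+r_{xxx}-6(r^2-\kappa^2)r_x$. Miura's identities read
\[
v_t+v_{xxx}+6vv_x=-(\partial_x+2r)Z,\qquad\tilde v_t+\tilde v_{xxx}+6\tilde v\tilde v_x=(\partial_x-2r)Z .
\]
By the first, $\psi^2Z$ is independent of $x$. It tends to zero at infinity, because $\psi^2r_t=\psi\psi_{xt}-\psi_x\psi_t$ with $\psi_t\in H^2$, and the other terms of $Z$ are bounded. So $Z=0$, and $\tilde v$ solves KdV. For general $v$ we approximate by smooth solutions, along which $r$ and $r_x$ converge locally uniformly. Thus $\tilde v$ is an entire solution, and
\begin{equation}\label{mkdv}
r_t+(r_{xx}+6\kappa^2r-2r^3)_x=0
\end{equation}
in the sense of distributions.

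Assume $\xi(v(0))=0$ and write $\xi(t)=\xi(v(t))$. Let $\chi$ be an even cutoff equal to one on $[-1,1]$, and let $\chi_R=\chi(\cdot/R)$ with $R\ge1$. As long as $|\xi(t)|\le R$, Lemma \ref{ground} and \eqref{mkdv} give
\[
\int\chi_Rr=2\kappa\xi(t)+\mathcal O(R^{1/2}),\qquad
\frac d{dt}\int\chi_Rr=\int\chi_R'''r+\int\chi_R'(6\kappa^2r-2r^3)=8\kappa^3+\mathcal O(R^{-1/2}).
\]
Hence $|\xi(t)-4\kappa^2t|\le C(R^{1/2}+|t|R^{-1/2})$ during this time. For a given $t_1$ take $R=C_1(1+|t_1|)$ with $C_1$ large. By continuity, $|\xi(t)|$ cannot reach $R$ while $|t|\le|t_1|$, and the claim follows.
\end{proof}

\subsection{The flux of mass}
The next estimate requires no smallness of $u$. Let $a>0$, and let $\omega>0$ be bounded and Lipschitz with $|\omega'|\le a\omega$. Put
\[
\theta(x)=e^{-\ell^2x^2},\qquad\ell=\Lambda a,\qquad\Omega=\frac{\theta^3*\omega}{\int\theta^3}.
\]
We have $e^{-a|y|}\le\omega(x-y)/\omega(x)\le e^{a|y|}$ and $\int\theta^2/\int\theta^3=\sqrt{3/2}<3/2$. So we can fix a universal $\Lambda$ such that
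\begin{equation}\label{weights}
\frac{\theta^2*\omega}{\int\theta^3}\le\frac32\Omega,\qquad\frac{\theta*\omega}{\int\theta^3}\le C\Omega,\qquad|\Omega'|\le a\Omega,\qquad|\Omega''|\le Ca^2\Omega .
\end{equation}

\begin{lemma}\label{flux}
There is a universal constant $C_*$ such that, for all $u\in H^1$,
\begin{equation}\label{flux1}
\int\big[(4u^3-3u_x^2)\Omega+u^2\Omega''\big]\le C_*(\kappa_1^2+a^2)\int u^2\Omega .
\end{equation}
If $\kappa_1>0$, then also
\begin{equation}\label{flux2}
\int\big[(4u^3-3u_x^2)\Omega+u^2\Omega''\big]\le C_*(\kappa_2^2+a^2)\int u^2\Omega+C_*\kappa_1^2\|u\|^2\int\psi^2\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta_y=\theta(\cdot-y)$ and $z=\theta_y^{1/2}$. Since $z\le1$ and $-zz''\le\ell^2$, we have
\[
\|(z\varphi)_x\|^2=\int(z^2\varphi_x^2-zz''\varphi^2)\le\|\varphi_x\|^2+\ell^2\|\varphi\|^2 .
\]
Now write $\int\theta_yu\varphi^2=\int u(z\varphi)^2$, and use $H_u\ge-\kappa_1^2$ or \eqref{form}. We obtain
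\begin{equation}\label{loc}
\kappa_1(\theta_yu)^2\le\kappa_1^2+\ell^2,\qquad\kappa_1(\theta_yu)^2\le\kappa_2^2+\ell^2+\kappa_1^2\int\theta_y\psi^2 .
\end{equation}
Next apply the second inequality of \eqref{ZF} to $\theta_yu$. Since $-\theta\theta''\le2\ell^2\theta^2$, this gives
\[
2\int\theta_y^3u^3\le\int\theta_y^2u_x^2+\Big(2\ell^2+\frac{12}5\kappa_1(\theta_yu)^2\Big)\int\theta_y^2u^2 .
\]
Multiply by $2\omega(y)/\int\theta^3$ and integrate in $y$. The left side becomes $4\int u^3\Omega$. By \eqref{weights}, the first term on the right is at most $3\int u_x^2\Omega$. The two bounds in \eqref{loc} now give \eqref{flux1} and \eqref{flux2}. In the term containing $\psi$ we use $\int\theta_y^2u^2\le\|u\|^2$.
\end{proof}

\subsection{Rigidity}
We measure the overlap between the largest soliton and the rest of the solution by
\[
\mathcal P(u)=\begin{cases}\int\psi(u)^2\psi(\tilde u)^2&\text{if }\kappa_2>0,\\ \int\psi(u)^2\tilde u^2&\text{if }\kappa_1>0=\kappa_2,\\ 0&\text{if }\kappa_1=0.\end{cases}
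\]
This function is Borel and translation invariant. By Lemma \ref{ground}, it vanishes exactly when $u\in\CM$ or $\kappa_1(u)=0$.

\begin{lemma}\label{rigid}
Let $v$ be an entire solution with $\kappa_1>0$, and write $\xi(t)=\xi(v(t))$.

{\rm(a)} We have $\mathcal P(v(t))\to0$ as $t\to+\infty$.

{\rm(b)} If $\kappa_2=0$ and $\sup_{t\le0}\int v(t)^2e^{a_0(x-\xi(t))}dx<\infty$ for some $a_0>0$, then $v(0)\in\CM$.
\end{lemma}

\begin{proof}
The eigenvalues are simple and conserved, so Lemmas \ref{ground} and \ref{speed} apply uniformly in time. If $\kappa_2>0$, they apply to $\tilde v$ as well. The two ground states are then uniformly localized and move with the different speeds $4\kappa_1^2$ and $4\kappa_2^2$. This proves (a) in that case.

Now let $\kappa_2=0$, so that $\kappa_1(\tilde v)=0$. Put $c=\kappa_1^2$ and choose $a$ with $C_*a^2\le c$. Take $\omega=e^{-a|x|}$ and $\phi(x)=\int_{-\infty}^x\Omega$. The function $\phi$ is positive, bounded and increasing, with $\phi(-\infty)=0$. By \eqref{kato} with $\eps=0$ and \eqref{flux1},
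\begin{equation}\label{mono}
t\mapsto\int\tilde v(t,x)^2\phi(x-x_0-ct)\,dx\quad\text{is nonincreasing, for every }x_0\in\R .
\end{equation}
For $t>0$ take $x_0=ct$ and compare the times $0$ and $t$. We get
\[
\phi(0)\int_{2ct}^\infty\tilde v(t)^2\le\int\tilde v(0)^2\phi(x-ct)\,dx\longrightarrow0\qquad(t\to+\infty).
\]
Since $\xi(t)=4ct+o(t)$, the ground state tends to zero uniformly on $x\le2ct$. This completes the proof of (a).

For (b) let $t\to-\infty$, so that $3ct-\xi(t)\to+\infty$. By Lemma \ref{ground} there is a point $y=y(t)\in[3ct,2ct]$ with $|r(t,y)+\kappa_1|^2\le C/|t|$. We have $\tilde v^2-v^2=4\partial_x(\kappa_1^2r-r^3/3)$ and $r(t,+\infty)=-\kappa_1$. Therefore
\[
\int_y^\infty\tilde v(t)^2\le\int_y^\infty v(t)^2+C|r(t,y)+\kappa_1|\longrightarrow0 ,
\]
where the hypothesis controls the integral of $v^2$. For $x\le y$ we have $\phi(x-ct)\le\phi(ct)\to0$. Hence $\int\tilde v(t)^2\phi(x-ct)\,dx\to0$. By \eqref{mono} with $x_0=0$, we conclude that $\int\tilde v(0)^2\phi=0$. So $\tilde v(0)=0$, and $v(0)\in\CM$.
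\end{proof}

\subsection{Time averages}\label{sec:av}

\begin{proof}[Proof of Theorem \ref{aver}]
It suffices to show that every subsequence has a further subsequence along which the averages tend to zero.

\emph{Step 1: an invariant measure.} Extend $v_n$ to all $t\in\R$ by its values at the endpoints, and write $S_{t,x}v=v(t+\cdot,x+\cdot)$. Each $v_n$ is uniformly continuous on $\R^2$. By \eqref{equi} and the $H^1$-bound, the family of all $S_{t,x}v_n$ is bounded and equicontinuous. Its closure $\mathcal Y$ under locally uniform convergence is therefore compact. On the locally compact space $\mathcal Y_0=\mathcal Y\setminus\{0\}$ define
\[
m_n=\frac1{T_n}\int_0^{T_n}\!\!\int_\R\delta_{S_{t,x}v_n}\,dx\,dt .
\]
The average in the theorem equals $\int g(v(0))\,m_n(dv)$.

A compact subset of $\mathcal Y_0$ is covered by finitely many sets $\{|v(s,y)|>c\}$ with $c>0$. Since $\|v_n(t)\|\le M$, Chebyshev's inequality gives
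\begin{equation}\label{locfin}
\sup_{n,t}\int|\Psi(S_{t,x}v_n)|\,dx<\infty\qquad\text{for every }\Psi\in C_c(\mathcal Y_0).
\end{equation}
Along a subsequence, $m_n$ thus converges vaguely to a Radon measure $m$, and $\int v(0,0)^2dm\le M^2$. The measure $m$ is invariant under translations in $x$. By \eqref{locfin} and $T_n\to\infty$, it is also invariant under translations in $t$.

For $\varphi\in C_c^\infty(\R^2)$, the residual $\mathcal K(v)=\iint(v\varphi_t+v\varphi_{xxx}+3v^2\varphi_x)$ is continuous on $\mathcal Y$. It is $\mathcal O(\eta_n)$ at $S_{t,x}v_n$, unless $t$ is within a bounded distance of $0$ or $T_n$. By \eqref{locfin}, $\int|\Psi\mathcal K|\,dm=0$ for all $\Psi\in C_c(\mathcal Y_0)$. Using a countable dense set of $\varphi$, we see that $m$ is carried by nonzero entire solutions.

\emph{Step 2: convergence of the averages.} Let $0\le\chi\le1$ be continuous on $\BM$, vanishing near $0$ and equal to one outside a neighborhood $U$ of $0$. Then $v\mapsto(\chi g)(v(0))$ belongs to $C_c(\mathcal Y_0)$. By Definition \ref{adm}, the integral of $(1-\chi)|g|$ against $m_n$ or $m$ is at most $(1+\|w\|_{L^1})M^2\sup_Ue$. Shrinking $U$, we obtain
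\[
\int g(v(0))\,dm_n\longrightarrow\int g(v(0))\,dm .
\]

\emph{Step 3: the support of $m$.} Let $\Psi$ be nonnegative or $m$-integrable. Insert $1=\int v(0,x)^2dx/\|v(0)\|^2$ and use the invariance in $x$. This gives
\begin{equation}\label{mtp}
\int\Psi(v)\,dm=\int\frac{v(0,0)^2}{\|v(0)\|^2}\Big(\int_\R\Psi(S_{0,x}v)\,dx\Big)dm .
\end{equation}
Let $\mathcal P_1=\min(\mathcal P,1)$. We use first the invariance in $t$, and then \eqref{mtp} with $\|v(-t)\|=\|v(0)\|$, to find
\[
\int\mathcal P_1(v(t))\,v(0,0)^2dm=\int\mathcal P_1(v(0))\,v(-t,0)^2dm=\int\mathcal P_1(v(0))\,v(0,0)^2dm .
\]
The measure $v(0,0)^2m(dv)$ is finite. By Lemma \ref{rigid}(a) and dominated convergence, the left side tends to zero as $t\to+\infty$. So the right side vanishes. Hence, almost everywhere for this measure, $v(0)\in\CM$ or $\kappa_1(v(0))=0$. In both cases $\bar g(v(0))=0$. Finally, \eqref{mtp} with $\Psi(v)=g(v(0))$ gives
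\[
\int g(v(0))\,dm=\int\frac{v(0,0)^2}{\|v(0)\|^2}\,\bar g(v(0))\,dm=0 .\qedhere
\]
\end{proof}

\end{document}
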